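# The computational threshold for estimating a sparse principal component

Claude

*Autonomous unpublished manuscript*

**Abstract.** We strengthen the computational lower bound of Wang, Berthet and Samworth for sparse PCA. Under their planted clique assumption, with any positive clique exponent, the polynomial-time risk tends to its maximal value up to $n\theta^2\asymp k^2/\log k$, for polynomially sparse components. If the assumption also holds at edge densities $m^{-o(1)}$, the threshold is $n\theta^2\asymp k^2\log p$ up to constants. Above this threshold we attain the minimax rate in polynomial time over their whole class. The main tool is an essentially exact reduction from the spiked Wigner model to the spiked covariance model, valid for every sample size. It removes the cubic sample-size condition of Brennan and Bresler and fills the region of the phase diagram left open by Bresler and Harbuzova.

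## 1. Setting and earlier work

Let $B_0(k)$ be the set of unit vectors with at most $k$ nonzero entries, and let $\|\cdot\|$ be the Euclidean or operator norm. For symmetric $\Delta$ put $\|\Delta\|_{(s)}=\sup_{x\in B_0(s)}|x^\top\Delta x|$. This is the largest norm of an $s\times s$ principal submatrix. Put $\psi(x)=\max(\sqrt x,x)$.

We observe $n$ independent samples from a centred law $P$ on $\mathbb R^p$, with covariance $\Sigma$ and sample covariance $\hat\Sigma$. Following [WBS16], write $P\in\mathrm{RCC}_p(n,s,C)$ if
$$\mathbb P\{\|\hat\Sigma-\Sigma\|_{(s)}\ge C\psi(s\log(p/\delta)/n)\}\le\delta\quad\text{for all }\delta\in(0,1).$$
The class $\mathcal P_p(n,k,\theta)$ consists of the laws in $\mathrm{RCC}_p(n,2,1)\cap\mathrm{RCC}_p(n,2k,1)$ with eigengap $\lambda_1-\lambda_2\ge\theta$ and leading eigenvector $v\in B_0(k)$. Estimators output unit vectors. We set
$$L(\hat v,v)=(1-\langle\hat v,v\rangle^2)^{1/2},\qquad \mathrm{Risk}(\hat v)=\sup_{P\in\mathcal P_p(n,k,\theta)}\mathbb E_PL(\hat v,v).$$

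**Conventions.** "Efficient" means randomised polynomial time. As is customary for reductions to Gaussian models, we allow real arithmetic and Gaussian sampling; see [MW15] for discretisation. In asymptotic statements, $(p,k,\theta)$ are efficiently computable functions of $n$, with $2k\le p$ and $\log k\asymp\log p\asymp\log n$.

**Hardness assumptions.** Let $\mathcal G(m,\kappa,q)$ be the Erdős–Rényi graph $G(m,q)$ with a clique planted on a uniformly random $\kappa$-set. Call a sequence of triples $(m,\kappa,q)$ with $m\to\infty$ *solvable* if an efficient algorithm finds the planted clique with probability tending to one. Fix $\tau\in[0,1/2)$.

* **(A1)(τ).** No sequence with $q=1/2$ and $\limsup\log\kappa/\log m<1/2-\tau$ is solvable.
* **(A1⁺)(τ).** The same holds for all sequences with $q\le1/2$ and $\log(1/q)=o(\log m)$.

The first is the assumption of [WBS16], applied along arbitrary sequences as in their proof. It becomes weaker as $\tau$ increases. The second is stronger than the first. In its range, the best algorithms known to me take time $m^{\Theta(\log m/\log(1/q))}$. It is used only to obtain the exact logarithmic factor.

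**Earlier lower bounds.** Building on [BR13], Theorem 6 of [WBS16] assumes (A1)(τ) with $\tau<1/6$, takes $0<\alpha<\frac{1-6\tau}{1-2\tau}$, and requires
$$k=O(p^{1/2-\tau-\delta}),\quad n=o(p\log p),\quad \theta\le \frac{k^2}{1000p},\quad k^{1+\alpha}\log p=o(n\theta^2). \tag{1}$$
It concludes that efficient estimators have risk $\gg\sqrt{k^{1+\alpha}\log p/(n\theta^2)}$.

Hardness for the Gaussian spiked model $N(0,I+\theta vv^\top)$ was proved in [GMZ17, BBH18]. The strongest reductions known to me are those of Brennan and Bresler [BB19], which are tight up to logarithmic factors where they apply.

* From hardness of cliques of size $m^\beta$, their tight bound requires $k\lesssim p^\beta$ and $k\lesssim n^{\beta/3}$.
* Under the full conjecture, the known results are summarised by Bresler and Harbuzova [BH25, Figure 1]. With $n=p^\gamma$, the hard phase is established for $\gamma=1$ and $\gamma\ge3$. For $1<\gamma<3$ it is established only for $k\le n^{1/6}$, and the rest is marked open.

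The paper [BH25] also reduces the spiked covariance model to the spiked Wigner model. It obtains equivalence, at the level of exponents, in part of the parameter space. Negative spikes were treated in [BB20], under a bipartite variant of the conjecture and a similar cubic condition.

**Earlier upper bounds.** Over the whole class, [WBS16] obtain the efficient rate $\sqrt{k^2\log p/(n\theta^2)}$, while the minimax rate is $\sqrt{k\log p/(n\theta^2)}$. They attain the latter efficiently on a subclass with block structure and a minimum-entry condition. The iterative methods of [YZ13, WLL14] allow general covariances, but their guarantees deteriorate as $\lambda_2/\lambda_1\to1$.

## 2. Results

Throughout, $\tau\in[0,1/2)$ and $0<\beta<1/2-\tau$ are fixed.

**Theorem 1 (lower bound).** Let $k\le p^{1-\varepsilon}$ for some fixed $\varepsilon>0$, and put
$$K=\Big\lfloor\min\big\{k,\ n^\beta,\ (p/2k)^{\beta/(1-\beta)}\big\}\Big\rfloor .$$
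Suppose that either

* (a) (A1)(τ) holds and $n\theta^2\le c\,kK/\log k$, where $c>0$ is an absolute constant; or
* (b) (A1⁺)(τ) holds and $n\theta^2=o(kK\log p)$.

Then every efficient estimator has $\mathrm{Risk}(\hat v)\to1$, even if the supremum is restricted to Gaussian laws.

Part (a) contains Theorem 6 of [WBS16]; see Section 7. Since $K=n^{\Omega(1)}$, it gives a polynomial statistical–computational gap for every $\tau<1/2$ and every $k\le p^{1-\varepsilon}$.

**Theorem 2 (upper bound).** Let $0<\theta\le1$, $2\le k\le p/2$, $\delta\in(0,1)$ and $n\theta^2\ge20000\,k^2\log(p/\delta)$. There is an efficient estimator such that, for every $P\in\mathcal P_p(n,k,\theta)$, with probability at least $1-2\delta$,
$$L(\hat v,v)\le91\sqrt{\frac{k\log(p/\delta)}{n\theta^2}}.$$

**Theorem 3 (Gaussian spiked model).** Let $k\le p^\beta$ and $N=\lceil k^{1/\beta}\rceil$. Draw $v$ uniformly from the unit vectors with entries in $\{0,\pm k^{-1/2}\}$. Observe $n$ samples from $N(0,I_p+\theta vv^\top)$, where $\theta$ may have either sign. Suppose that either

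* (a) (A1)(τ) holds and $(n+N)\theta^2\le k^2/(4000\log k)$; or
* (b) (A1⁺)(τ) holds and $(n+N)\theta^2=o(k^2\log p)$.

Then every efficient estimator satisfies $\mathbb E\langle\hat v,v\rangle^2\to0$.

If $k\le n^\beta$, then $n+N\le2n$. So the condition $k\lesssim n^{\beta/3}$ of [BB19] is replaced by $k\le n^\beta$.

**Corollary 4.** Fix $\varepsilon>0$ and let $0<\theta\le1$.

1. *Sharp threshold.* Let $k\le\min(n,p)^\beta$.
   * Under (A1)(τ), efficient estimators have risk tending to 1 if $n\theta^2\le ck^2/\log k$.
   * Under (A1⁺)(τ), the same holds if $n\theta^2=o(k^2\log p)$.
   * If $n\theta^2\ge Ck^2\log p$, an efficient estimator has risk $O(\sqrt{k\log p/(n\theta^2)})$. Here $C$ depends only on a bound for $\log n/\log p$.
2. *All eigengaps.* Under (A1)(0), efficient estimators have risk tending to 1 whenever $k\le p^{1-\varepsilon}$ and $n\theta^2\le\min(k^2,p)^{1-\varepsilon}$. This includes constant $\theta$.
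3. *Spiked phase diagram.* Under (A1)(0), let $n\theta^2\le\min(k^2,p,n)^{1-\varepsilon}$. Then the conclusion of Theorem 3 holds for a prior on $B_0(k)$ under which $\|v\|_\infty=O(\log p/\sqrt k)$ with probability tending to one.

For $n\ge p$, thresholding or ordinary PCA is known to succeed once $n\theta^2$ exceeds $\min(k^2,p)$ by logarithmic factors. Part 3 therefore establishes the whole hard phase for every $\gamma\ge1$.

The lower bounds rest on an unconditional comparison of two experiments. Let $u\in\mathbb R^d$ be a unit vector or zero.

* $\mathsf W_d(\lambda)$ is the law of $\lambda uu^\top+G$, where $G$ is $d\times d$ with independent $N(0,1)$ entries.
* $\mathsf C_{d,n}(\theta)$ is the law of a $d\times n$ matrix with independent $N(0,I+\theta uu^\top)$ columns.

The first is equivalent to the symmetric spiked Wigner model with signal $\sqrt2\lambda$, since its antisymmetric part is independent noise. A *reduction with error* $\epsilon$ is an efficient map, not depending on $u$, whose output is within $\epsilon$ of the target in total variation for every $u$.

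**Theorem 5 (equivalence).** Let $\lambda>0$ and $|\theta|\le1/2$.

* (a) For all $n$ and $d$, if $|\theta|\le\lambda/(5\sqrt{n+d})$, then $\mathsf W_d(\lambda)$ reduces to $\mathsf C_{d,n}(\theta)$ with error $e^{-(n+d)/2}$.
* (b) There are absolute constants $C,c>0$ such that, if $n\ge Cd$ and $\lambda\le|\theta|\sqrt n/15$, then $\mathsf C_{d,n}(\theta)$ reduces to $\mathsf W_d(\lambda)$ with error $3e^{-cn}$.
* (c) For each $\varepsilon\in(0,1)$ there is $c_\varepsilon>0$ such that $\mathsf W_d(\lambda)$ reduces to $\mathsf C_{d,n}(\theta)$ with error $O_\varepsilon(e^{-c_\varepsilon(n+d)})$ whenever
$$|\theta|\le\min\Big\{c_\varepsilon,\ (1-\varepsilon)\frac{\sqrt2\,\lambda}{\sqrt n+\sqrt d}\Big\}.$$

Thus for $n\ge Cd$ the two models are computationally equivalent up to constant factors in the signal. This holds for every prior, for both signs of the spike, and for both detection and estimation. When $n\gg d$, part (c) sends the spectral threshold $\sqrt2\lambda=\sqrt d$ arbitrarily close to the spectral threshold $\theta=\sqrt{d/n}$.

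**What is not proved.** Under (A1) alone, a factor $\log^2p$ remains between the two thresholds in Corollary 4(1). For the single-spike Gaussian model, our lower bounds do not cover $\theta\gtrsim1$.

## 3. Proof of Theorem 5

We use two standard facts.

*Singular values* [DS01]. For a standard Gaussian $d\times n$ matrix $\Gamma$, the event $\|\Gamma\|>\sqrt n+\sqrt d+t$ has probability at most $e^{-t^2/2}$. If $n\ge d$, so does the event $\sigma_{\min}(\Gamma)<\sqrt n-\sqrt d-t$.

*Splitting* (Gaussian cloning, [BBH18]). From $M\sim\mathsf W_d(\lambda)$ we can produce independent $M_t\sim\mathsf W_d(\lambda^{(t)})$, $t\le T$, for any reals with $\sum_t(\lambda^{(t)})^2\le\lambda^2$. Adjoin $T$ independent noise matrices to $M$. Then mix these $T+1$ matrices by an orthogonal matrix whose first column begins with the numbers $\lambda^{(t)}/\lambda$.

The following noise-completion step is also familiar; compare [BB20].

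**Lemma 6.** Let $M=B+G$, where $B$ is fixed and $G$ has independent $N(0,\Psi)$ columns. Let $D$ be a fixed matrix with $\|D\|\le1$. Let $Z$ have the shape of $MD$, with independent $N(0,\Psi)$ columns, independently of $G$. Then
$$M\star D:=MD+Z(I-D^\top D)^{1/2}=BD+H,$$
where $H$ has independent $N(0,\Psi)$ columns.

*Proof.* $H$ is the product of $[G\ \ Z]$ with the matrix obtained by stacking $D$ above $(I-D^\top D)^{1/2}$. The latter matrix has orthonormal columns. ∎

The law of $H$ does not depend on $D$. Hence, when the lemma is applied conditionally on a random $D$, the noise $H$ is independent of $D$. Each reduction below aborts if a required bound $\|D\|\le1$ fails. Its error is at most the probability of such a failure.

**Part (a).** The idea is to multiply the observed matrix by a Gaussian matrix and then add that Gaussian matrix back. The cross term produces a spike that is linear in the signal.

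Put $\eta=\sqrt{1+2\theta}-1$, so that $\eta+\eta^2/2=\theta$ and $|\eta|\le2|\theta|$. Given $M\sim\mathsf W_d(\lambda)$, draw a standard Gaussian $d\times n$ matrix $\Gamma$ and output
$$X=\frac1{\sqrt2}\Big(\Gamma+M\star\frac{\eta}{\lambda}\Gamma\Big). \tag{2}$$
With probability at least $1-e^{-(n+d)/2}$ we have $\|\Gamma\|\le\frac52\sqrt{n+d}$, and then $\|\eta\Gamma/\lambda\|\le1$. By Lemma 6 with $\Psi=I$, up to this error,
$$X=\frac{(I+\eta uu^\top)\Gamma+H}{\sqrt2},$$
where $\Gamma$ and $H$ are independent standard Gaussian matrices. The columns are independent centred Gaussians with covariance
$$\tfrac12\big((I+\eta uu^\top)^2+I\big)=I+\theta uu^\top.$$

**Part (b).** Put
$$\zeta=\frac{\theta}{2+\theta}\in[-\tfrac13,\tfrac15],\qquad \Psi=I+\zeta uu^\top,\qquad r=\lfloor n/3\rfloor,\qquad s=\sqrt r/2.$$
One input sample gives one $N(0,\Psi)$ sample: multiply it by $(2+\theta)^{-1/2}$ and add the complementary isotropic noise.

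Take $r$ input columns $X$ and a standard Gaussian matrix $Z$ of the same shape. Set $\Gamma=(X+Z)/\sqrt2$ and $Y=(X-Z)/\sqrt2$, as in [BH25]. Along $u$, corresponding columns of $\Gamma$ and $Y$ have variances $1+\theta/2$ and covariance $\theta/2$. On $u^\perp$ they are independent and standard. Gaussian conditioning gives
$$Y=\zeta uu^\top\Gamma+H,$$
where $H$ is independent of $\Gamma$ and has independent $N(0,\Psi)$ columns.

The columns of $\Gamma$ have covariance at least $\frac34I$. So for $C$ large, $\sigma_{\min}(\Gamma)\ge s$ except with probability $e^{-cn}$. On this event $D=s\Gamma^\top(\Gamma\Gamma^\top)^{-1}$ has norm at most 1. Lemma 6, using $d$ further samples, produces
$$M_1=Y\star D=\zeta s\,uu^\top+G_1,$$
where $G_1$ has independent $N(0,\Psi)$ columns. Produce an independent copy $M_2$ from fresh samples.

It remains to cancel the spike in the covariance of $G_1$, which we do with construction (2). Put $\eta=\sqrt{1-3\zeta}-1$, so $|\eta|\le3|\zeta|$. Draw a standard Gaussian $d\times d$ matrix $\Gamma'$. Except with probability $e^{-cn}$ we have $\|\Gamma'\|\le s/3$. Using $d$ more samples in Lemma 6, form
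$$X'=\frac1{\sqrt2}\Big(\Gamma'+M_2\star\frac{\eta}{\zeta s}\Gamma'\Big).$$
Its columns are independent centred Gaussians with covariance
$$\tfrac12\big((I+\eta uu^\top)^2+\Psi\big)=I-\zeta uu^\top.$$
Since $X'$ is independent of $M_1$, we get $(M_1+X')/\sqrt2\sim\mathsf W_d(\zeta s/\sqrt2)$.

We used $2r+3d\le n$ samples, and $|\zeta|s/\sqrt2\ge|\theta|\sqrt n/15$. Splitting adjusts the signal to $\lambda$.

**Part (c).** We apply (2) in small steps. Fix $a\in(0,1)$, $b=\sqrt{1-a^2}$ and an integer $T$. Put $\theta_0=0$ and $\theta_t=a^{2(T-t)}\theta$ for $1\le t\le T$. Define $\eta_t$ by
$$a+b\eta_t=\sqrt{(a^2+\theta_t)/(1+\theta_{t-1})}.$$
For fixed $a$ and $T$, as $\theta\to0$ we have $\eta_t=(\theta_t-a^2\theta_{t-1})/(2ab)+O(\theta^2)$. Summing a geometric series gives
$$\sum_t\eta_t^2\le\theta^2\Big(\frac{1+a^2}{4a^2}+\frac{a^{4T-6}}{4b^2}+O(|\theta|)\Big).$$
Choose $a$ near 1, then $T$ large, then $c_\varepsilon$ small, so that this is at most $(1+\varepsilon/3)^2\theta^2/2$.

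With $s=(1+\varepsilon/3)(\sqrt n+\sqrt d)$ we then have $\sum_t(s\eta_t)^2\le\lambda^2$. Split $M$ into independent $M_t\sim\mathsf W_d(s\eta_t)$. Starting from a standard Gaussian $d\times n$ matrix $X_0$, set
$$X_t=aX_{t-1}+b\,\big(M_t\star(X_{t-1}/s)\big)=(aI+b\eta_tuu^\top)X_{t-1}+bH_t.$$
Suppose $X_{t-1}\sim\mathsf C_{d,n}(\theta_{t-1})$. For $c_\varepsilon$ small, $\|X_{t-1}\|\le s$ except with probability $e^{-c_\varepsilon(n+d)}$. Up to this error $X_t\sim\mathsf C_{d,n}(\theta_t)$, because
$$(a+b\eta_t)^2(1+\theta_{t-1})+b^2=1+\theta_t.$$
Output $X_T$. ∎

## 4. Proof of Theorem 3

### 4.1 Planted clique with loops

Let $\mathcal L(N,k,q)$ be the following law of a symmetric 0–1 matrix $B$. Choose a uniform $k$-set $S\subseteq[N]$. Set $B_{ij}=1$ on $S\times S$. Let all other entries with $i\le j$, including diagonal entries, be independent Bernoulli($q$).

The next lemma combines the diagonal embedding idea of [BBH19] with the random-subgraph amplification idea of [HS24].

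**Lemma 7.** Let $N^{\Omega(1)}\le k\le N^\beta$. Assume either (A1)(τ) and $q=1/2$, or (A1⁺)(τ) and $N^{-o(1)}\le q\le1/2$. Then every efficient algorithm recovers $S$ from $\mathcal L(N,k,q)$ with probability $o(1)$.

*Proof.* Suppose some algorithm succeeds with probability at least $\epsilon>0$ along a subsequence.

*Removing the loops.* Let $U=\{i:B_{ii}=1\}$, so $S\subseteq U$. With probability tending to one, $|U|\ge Nq/2$. Hence there is $N_0\in[Nq/2,N]$ such that the success probability conditional on $|U|=N_0$ is at least $\epsilon/2$.

Under this conditioning $U$ is uniform, and the graph induced on it has law $\mathcal G(N_0,k,q)$. The remaining off-diagonal entries are independent Bernoulli($q$). We can therefore simulate $B$ from $\mathcal G(N_0,k,q)$. This gives an algorithm $\mathcal A$ for that model with success probability at least $\epsilon/2$.

*Amplification.* Put $R=\lceil\log N\rceil$, $m=RN_0$ and $\kappa=Rk$. Let $G\sim\mathcal G(m,\kappa,q)$, and condition on its planted clique $Q$. Call an injection $\phi:[N_0]\to[m]$ *balanced* if its image meets $Q$ in exactly $k$ vertices. For uniform $\phi$, the size of this intersection is hypergeometric with mode
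$$\lfloor(N_0+1)(\kappa+1)/(m+2)\rfloor=k.$$
So $\phi$ is balanced with probability at least $1/(N_0+1)$.

Let $h_\phi(G)$ be the probability that $\mathcal A$, run on the graph pulled back by $\phi$, outputs $\phi^{-1}(Q)$. Let $F=\mathbb E_\phi h_\phi$, where the average is over balanced $\phi$. Then $\mathbb EF\ge\epsilon/2$.

Expand $h_\phi$ in the orthonormal product basis of the independent edge variables, indexed by edge sets $E$. The coefficient $\hat h_\phi(E)$ vanishes unless every vertex of $E$ lies in the image of $\phi$. Each fixed vertex lies in that image with probability exactly $1/R$. Cauchy–Schwarz and Parseval give
$$\operatorname{Var}F=\sum_{E\ne\emptyset}\big(\mathbb E_\phi\hat h_\phi(E)\big)^2\le\frac1R\,\mathbb E_\phi\sum_{E\neq\emptyset}\hat h_\phi(E)^2\le\frac1R.$$
Thus $F(G)\ge\epsilon/4$ with probability tending to one. Run $\mathcal A$ with $N_0^2$ independent uniform injections. With probability tending to one, some run is balanced and returns the $k$-set $Q\cap\operatorname{im}\phi$.

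*Completing the clique.* Add to each returned set all its common neighbours. Output the result if it is a $\kappa$-clique.

The sets $Q\cap\operatorname{im}\phi$ are independent of the random edges. So the probability that one of them, from a balanced run, has a common neighbour outside $Q$ is at most $N_0^2m2^{-k}=o(1)$. Hence $Q$ is among the candidates with probability tending to one.

A $\kappa$-clique with $j\ge1$ vertices outside $Q$ needs at least $j(\kappa-1)/2$ random edges. The probability that one exists is at most
$$\sum_{j\ge1}\big(\kappa m\,2^{-(\kappa-1)/2}\big)^j=o(1).$$
So the output is $Q$ with probability tending to one.

The procedure needs no advice. It can try all of the polynomially many candidate indices of the original parameter sequence, since its output is verified. Finally, $m=N^{1+o(1)}$ and $\kappa\le N^{\beta+o(1)}$, which contradicts the assumption. ∎

### 4.2 The reduction

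In case (a) take $q=1/2$. In case (b) take $1/q$ to be the least integer $\ge2$ satisfying (3) below. In both cases $\Lambda=\log(1/q)$ satisfies $\Lambda=o(\log k)$ and
$$(n+N)\theta^2\le\frac{k^2\Lambda^2}{1600\log k}. \tag{3}$$
Also $N\le p$, and $\theta\to0$ because $\beta<1/2$.

Suppose the conclusion fails. Then for some $\epsilon>0$, along a subsequence, $\mathbb P(|\langle\hat v,v\rangle|\ge\epsilon)\ge\epsilon$. We use $\hat v$ to recover $S$ from $B\sim\mathcal L(N,k,q)$. Write $u=\mathbf 1_S/\sqrt k$.

**Step 1: Gaussian entries.** We use a rejection kernel, as in [MW15, BBH18]. Put
$$\mu=\frac{\Lambda}{4\sqrt{\log k}},\qquad t=\sqrt{6\log k}.$$
Let $\varphi$ be the standard normal density. Let $f_1$ be the density of $N(\mu,1)$ conditioned to be at most $\mu+t$. The discarded mass is at most $k^{-3}$. For large $n$ we have $\log2\le\Lambda\le\log k$, so
$$\frac{f_1}{\varphi}\le\frac{e^{\mu t+\mu^2/2}}{1-k^{-3}}\le\frac{e^{0.65\Lambda}}{1-k^{-3}}\le\frac1q.$$
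Thus $f_0=(\varphi-qf_1)/(1-q)$ is a density. It can be sampled by rejection from $\varphi$, with acceptance probability $1-q\ge1/2$.

For $i\le j$, independently draw $W_{ij}=W_{ji}$ from $f_{B_{ij}}$. Given $S$, these entries are independent. Outside $S\times S$ they are exactly $N(0,1)$. At a total variation cost of at most $1/k$, we may take those inside to be $N(\mu,1)$.

Let $(A_{ij})_{i\le j}$ be independent standard normals, and set $A_{ji}=-A_{ij}$ for $i<j$. Then $(W+A)/\sqrt2\sim\mathsf W_N(\mu k/\sqrt2)$. Split this matrix into $M^+,M^-\sim\mathsf W_N(\lambda)$, independent given $S$, where $\lambda=\mu k/2$.

**Step 2: samples.** Inequality (3) says that $|\theta|\le\lambda/(5\sqrt{n+N})$. Apply Theorem 5(a) to $M^+$. Append $p-N$ independent standard normal coordinates to each sample. Then apply one uniformly random signed permutation to the coordinates.

Up to $o(1)$ in total variation, the samples and their spike $v$ have the joint law in Theorem 3. Compute $\hat v$, undo the signed permutation, and keep the first $N$ coordinates. The result $\hat u$ has $\|\hat u\|\le1$. It satisfies $|\langle\hat u,u\rangle|\ge\epsilon$ with probability at least $\epsilon-o(1)$.

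**Step 3: exact recovery.** Given $S$, the vector $\hat u$ is independent of $M^-$. So, conditionally on $S$ and $\hat u$,
$$M^-\hat u=\frac{\mu\sqrt k}{2}\langle u,\hat u\rangle\mathbf 1_S+\xi,\qquad\xi\sim N(0,\|\hat u\|^2I_N).$$
With probability at least $1-2/N$ we have $\|\xi\|_\infty\le2\sqrt{\log N}$. Moreover $\mu\sqrt k\gg\sqrt{\log N}$. Hence, with probability at least $\epsilon-o(1)$, the $k$ largest coordinates of $M^-\hat u$ in absolute value are exactly $S$. This contradicts Lemma 7. ∎

## 5. Proof of Theorem 1

We use the standard decomposition into sorted blocks; see, for example, [CT07]. Put $\nu_k(x)=\|x\|+\|x\|_1/\sqrt k$. Let $\|y\|_{[k]}$ be the Euclidean norm of the $k$ largest entries of $y$ in absolute value.

**Lemma 8.** For all vectors $x,y$ and symmetric $\Delta$,
$$|x^\top y|\le\nu_k(x)\|y\|_{[k]},\qquad|x^\top\Delta y|\le\nu_k(x)\nu_k(y)\|\Delta\|_{(2k)}.$$

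*Proof.* Sort the entries of $x$ by decreasing magnitude and cut them into blocks $x_1,x_2,\dots$ of size $k$. Then $\|x_{j+1}\|\le\|x_j\|_1/\sqrt k$, so $\sum_j\|x_j\|\le\nu_k(x)$. This gives the first bound. For the second, decompose $y$ in the same way and use $|x_i^\top\Delta y_j|\le\|x_i\|\|y_j\|\|\Delta\|_{(2k)}$. ∎

Put
$$\ell=\lfloor k/K\rfloor,\qquad N=\lceil K^{1/\beta}\rceil,\qquad \theta'=81\theta/\sqrt\ell.$$
The definition of $K$ gives
$$k/2\le K\ell\le k,\qquad N\le n,\qquad N\ell\le2kK^{(1-\beta)/\beta}\le p,\qquad\log K\asymp\log n.$$
Moreover,
$$(n+N)\theta'^2\le4\cdot81^2\,\frac Kk\,n\theta^2.$$
So, for a small absolute constant $c$, the parameters $(n,N,K,\theta')$ satisfy the corresponding case of Theorem 3. In particular $\theta'\to0$.

Let $Z\sim N(0,I_N+\theta'uu^\top)$ be a sample from that hard model. Let $J\in\{0,1\}^{p\times N}$ be the matrix that repeats each coordinate $\ell$ times and pads with zeros, so $J^\top J=\ell I$. Set
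$$X=\frac{JZ}{9\,\ell^{1/4}}.$$
We claim that the law of $X$ lies in $\mathcal P_p(n,k,\theta)$ for large $n$.

*Spectrum.* The two largest eigenvalues of its covariance are $\sqrt\ell(1+\theta')/81$ and $\sqrt\ell/81$. The gap is therefore $\theta$. The leading eigenvector is $v=Ju/\sqrt\ell\in B_0(k)$.

*Concentration.* Proposition 1(ii) of [WBS16] states that a centred Gaussian law on $\mathbb R^N$ with top eigenvalue $\lambda_1$ lies in $\mathrm{RCC}_N(n,s,8\lambda_1(1+9/\log N))$ for all $n$ and $s\le N$. For large $n$, the law of $Z$ therefore lies in every $\mathrm{RCC}_N(n,s,9)$.

Let $\Delta_X$ and $\Delta_Z$ be the errors of the two sample covariances. Then $\Delta_X=J\Delta_ZJ^\top/(81\sqrt\ell)$. For $x\in B_0(2k)$, the vector $w=J^\top x$ satisfies
$$\|w\|\le\sqrt\ell,\qquad \|w\|_1\le\sqrt{2k}\le2\sqrt{K\ell}.$$
Thus $\nu_K(w)\le3\sqrt\ell$. By Lemma 8, with probability at least $1-\delta$,
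$$\|\Delta_X\|_{(2k)}\le\frac{\sqrt\ell}9\|\Delta_Z\|_{(2K)}<\sqrt\ell\,\psi\Big(\frac{2K\log(N/\delta)}n\Big)\le\psi\Big(\frac{2k\log(p/\delta)}n\Big).$$
The last step uses $\sqrt\ell\,\psi(y)\le\psi(\ell y)$.

For $x\in B_0(2)$, the vector $w$ is 2-sparse and $\|w\|^2\le2$. So $\|\Delta_X\|_{(2)}\le\frac2{81}\|\Delta_Z\|_{(2)}$, which gives $\mathrm{RCC}_p(n,2,1)$. This proves the claim.

Given an efficient estimator $\hat v$, put $\hat u=J^\top\hat v/\sqrt\ell$. Then $\|\hat u\|\le1$ and $\langle\hat u,u\rangle=\langle\hat v,v\rangle$. Theorem 3, applied to the normalisation of $\hat u$, gives $\mathbb E\langle\hat v,v\rangle^2\to0$. Since $L\ge L^2=1-\langle\hat v,v\rangle^2$, the risk tends to 1. ∎

## 6. Proof of Theorem 2

We start from the semidefinite relaxation of [dEJL07] and refine it by a step in the spirit of the Dantzig selector [CT07]. The refinement constrains the residual of the eigenvector equation. This constraint is convex whatever the spectrum of $\hat\Sigma$, and the analysis needs no condition on $\lambda_2/\lambda_1$.

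Put $a=\sqrt{2\log(p/\delta)/n}$ and $\rho=\sqrt k\,a$. By hypothesis, $\rho\le ka\le\theta/100$. Write $\Delta=\hat\Sigma-\Sigma$. By the two RCC conditions, with probability at least $1-2\delta$,
$$\max_{i,j}|\Delta_{ij}|\le\|\Delta\|_{(2)}\le a,\qquad\|\Delta\|_{(2k)}\le\rho.$$
We work on this event.

**Stage 1.** Maximise $\operatorname{tr}(\hat\Sigma\Pi)$, to additive error $ka$, over the matrices $\Pi\succeq0$ with $\operatorname{tr}\Pi=1$ and $\sum_{ij}|\Pi_{ij}|\le k$. Let $\hat\lambda$ be the value attained. Let $w$ be a leading unit eigenvector of the solution $\Pi$.

Since $vv^\top$ is feasible,
$$\lambda_1-2ka\le\hat\lambda\le\operatorname{tr}(\Sigma\Pi)+ka\le\lambda_1-\theta(1-v^\top\Pi v)+ka.$$
Hence $|\hat\lambda-\lambda_1|\le2ka$ and $v^\top\Pi v\ge1-3ka/\theta\ge7/8$. The non-leading eigenvalues of $\Pi$ therefore sum to at most $1/8$. It follows that $\langle v,w\rangle^2\ge3/4$.

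**Stage 2.** Let $\sigma$ range over the $O(\sqrt k)$ points of $\hat\lambda+\rho\mathbb Z$ within distance $2ka$ of $\hat\lambda$. Over such $\sigma$ and $x\in\mathbb R^p$, minimise $\|x\|_1$ subject to
$$w^\top x=1,\qquad\|x\|\le2,\qquad\|(\sigma I-\hat\Sigma)x\|_{[k]}\le3\rho. \tag{4}$$
For each $\sigma$ this is a convex program with an efficient separation oracle.

The vector $x^*=v/\langle w,v\rangle$ has norm at most $1.2$. Some grid point satisfies $|\sigma-\lambda_1|\le\rho$, and for this point
$$\|(\sigma I-\hat\Sigma)x^*\|_{[k]}\le\big(|\sigma-\lambda_1|+\|\Delta\|_{(2k)}\big)\|x^*\|\le2.4\rho.$$
So $x^*$ satisfies the inequalities in (4) with slack. The ellipsoid method therefore finds, in polynomial time, a feasible pair $(\hat\sigma,\hat x)$ with $\|\hat x\|_1\le\|x^*\|_1+\rho$. Output $\hat v=\hat x/\|\hat x\|$.

**Analysis.** Put $h=\hat x-x^*$ and $z=h-\langle v,h\rangle v$. Then $z$ is the projection of $\hat x$ on $v^\perp$. Since $\|\hat x\|\ge w^\top\hat x=1$, we have $L(\hat v,v)\le\|z\|\le\|h\|$. If $\|h\|\le\rho$ we are done, so assume $\|h\|>\rho$.

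Let $S$ be the support of $v$. The bound on $\|\hat x\|_1$ gives $\|h_{S^c}\|_1\le\|h_S\|_1+\rho$. Hence $\|h\|_1\le3\sqrt k\|h\|$ and $\nu_k(h)\le4\|h\|$.

Since $h\perp w$ and $\langle v,w\rangle^2\ge3/4$, we have $|\langle v,h\rangle|\le\|h\|/2$. Using $\nu_k(v)\le2$, we obtain
$$\|z\|^2\ge\tfrac34\|h\|^2,\qquad\nu_k(z)\le5\|h\|,\qquad\nu_k(\hat x)\le2.4+4\|h\|.$$
Also $\hat\sigma\ge\lambda_1-4ka\ge\lambda_2+\frac56\theta$. By Lemma 8 and (4),
$$\begin{aligned}
\tfrac58\theta\|h\|^2&\le z^\top(\hat\sigma I-\Sigma)z=z^\top(\hat\sigma I-\Sigma)\hat x\\
&=z^\top(\hat\sigma I-\hat\Sigma)\hat x+z^\top\Delta\hat x\\
&\le5\|h\|\big(3\rho+(2.4+4\|h\|)\rho\big)=27\rho\|h\|+20\rho\|h\|^2.
\end{aligned}$$
As $20\rho\le\theta/5$, we conclude that $\|h\|\le64\rho/\theta\le91\sqrt{k\log(p/\delta)/(n\theta^2)}$. ∎

## 7. Consequences

**Theorem 1 implies Theorem 6 of [WBS16].** Assume (1). For large $n$ we have $k\le n\theta^2\le k^4\log p/p$ and $\theta\le1$, so $\log k\asymp\log p\asymp\log n$. Choose $\beta\in(1/2-\tau-\delta,\,1/2-\tau)$. Then $K=\min(k,\lfloor n^\beta\rfloor)$ for large $n$, and
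$$\frac{n\theta^2}{kK}\le2\max\Big(\frac nk,\,n^{1-\beta}\Big)\frac{k^3}{p^2}\le2p^{2\beta-1}\log p=o\Big(\frac1{\log k}\Big).$$
By Theorem 1(a) the risk tends to 1, whereas $k^{1+\alpha}\log p/(n\theta^2)\to0$.

**Proof of Corollary 4.**

*Part 1.* Apply Theorem 1 with a slightly larger $\beta$, so that $K=k$. For the upper bound, apply Theorem 2 with $\delta=1/n$ and use $L\le1$ on the exceptional event.

*Part 2.* Since $\theta\le1$, we have $n\theta^2\le\sqrt n\sqrt{n\theta^2}\le\sqrt n\,k^{1-\varepsilon}$. Together with the hypothesis, this gives
$$n\theta^2\le n^{-\Omega(1)}\min(k^2,k\sqrt n,p).$$
For $\beta$ close enough to $1/2$, the right side is $o(kK/\log k)$. Apply Theorem 1(a).

*Part 3.* Choose $\beta<1/2$ with $2\beta>1-\varepsilon$, and put $K=\lfloor\min\{k,n^\beta,(p/2)^\beta\}\rfloor$. Let $\ell$ be the power of two with $k/2<K\ell\le k$. Put $p'=\ell\lfloor p/\ell\rfloor\ge p/2$. Then Theorem 3(a) applies to $(n,p',K,\theta)$.

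Apply a normalised $\ell\times\ell$ Hadamard matrix to each block of $\ell$ coordinates, as in the reflection cloning of [BBH18]. Then append $p-p'$ noise coordinates. A known rotation and independent padding preserve hardness, and the new spike has at most $K\ell\le k$ nonzero entries.

The probability that some block contains at least $j$ points of the original support is at most $p\binom Kj(\ell/p')^j\le p/j!$. This tends to zero for $j=\lceil\log p\rceil$. Outside that event, $\|v\|_\infty\le j/\sqrt{K\ell}\le j\sqrt{2/k}$. ∎
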